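\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}{Claim}[theo]
\newtheorem*{prob}{Open problem}
\newenvironment{claimproof}{\noindent\textit{Proof of the claim.}}{\hfill$\blacksquare$\medskip}

\newcommand{\eg}{\operatorname{eg}}
\newcommand{\MU}{\textsc{Min UnCut}}

\title{The approximability of the genus of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thomassen proved in 1989 that computing the orientable genus of a graph is NP-hard. It has remained open how well the genus can be approximated, and whether it is certified, up to a constant factor, by a recognizable family of forbidden minors. The best published approximation ratios are polynomial in the number of vertices, while a constant ratio had not been ruled out.

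We show that approximating the genus is equivalent, up to a constant factor, to approximating \MU{}, the problem of making a graph bipartite by deleting the fewest edges. This gives a randomized polynomial-time algorithm that embeds every graph of genus $g$ in an orientable surface of genus $O(g\sqrt{\log (g+2)})$. It also shows that every ratio below $11/8$ is NP-hard and that, under the Unique Games Conjecture, so is every constant ratio. In particular, under this conjecture and $\mathrm{NP}\neq\mathrm{coNP}$, orientable surfaces have no explicit Kuratowski theorem, even if a constant factor may be lost in the genus.

The main ingredient is a rigidity theorem for arbitrary graphs: two embeddings of Euler genus $h$ and $h'$ have the same one-sided cycles once $O(h+h')$ suitable vertices are deleted.
\end{abstract}

\section{Introduction}

The \emph{genus} $g(G)$ of a graph $G$ is the least genus of an orientable surface in which $G$ embeds. By a theorem of Robertson and Seymour \cite{GM8}, the graphs of genus at most $g$ are characterized by finitely many excluded minors. Among orientable surfaces, the list is known only for the sphere. Houdaigoui and Kawarabayashi \cite{HK} recently announced an almost quadratic bound on the order of the excluded minors for a surface. They motivate it by two goals: describing the obstructions explicitly, and obtaining better algorithms for graphs on surfaces.

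When $g$ is part of the input, the exact versions of both goals run into Thomassen's theorem that computing $g(G)$ is NP-hard \cite{Tho}. (For fixed $g$, Mohar \cite{Moh99} gave a linear-time algorithm.) The natural questions are therefore approximate. Can one efficiently find an embedding of genus $O(g(G))$? Is there a recognizable family of minors that always certifies a lower bound of $\Omega(g(G))$?

Chen, Kanchi and Kanevsky \cite{CKK} gave an $O(\sqrt n)$-approximation for $n$-vertex graphs of bounded degree. Chekuri and Sidiropoulos obtained the following guarantee.

\begin{theo}[\cite{CS}]
A graph of genus $g$ with $n$ vertices and maximum degree $\Delta$ can be embedded in polynomial time in an orientable surface of genus $O(\Delta^3g^{14}\log^{19/2}n)$.
\end{theo}

For the Euler genus, where nonorientable surfaces are allowed, Kawarabayashi and Sidiropoulos obtained a ratio $n^{1-\delta}$, for some $\delta>0$, in general graphs \cite{KS15}, and a polylogarithmic ratio in graphs of bounded degree \cite{KS19}. To our knowledge, a constant ratio had not been ruled out for either parameter.

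We determine the approximability of the genus in terms of a classical cut problem. In \MU{}, one colors the vertices of a graph with two colors so as to minimize the number of monochromatic edges. Our main result is the following.

\begin{theo}\label{main}
There is a constant $C$ such that the following hold for all $\alpha\ge1$ and $\varepsilon>0$.
\begin{enumerate}
\item[(a)] If \MU{} has a polynomial-time $\alpha$-approximation, then the genus has a polynomial-time $C\alpha$-approximation.
\item[(b)] If the genus of graphs of maximum degree $4$ has a polynomial-time $\alpha$-approximation, then \MU{} has a polynomial-time $(1+\varepsilon)\alpha$-approximation.
\end{enumerate}
\end{theo}

Together with known results on \MU{}, the two reductions give the next theorem.

\begin{theo}\label{ratios}
There is a randomized polynomial-time algorithm that embeds every graph of genus $g$ in an orientable surface of genus $O(g\sqrt{\log(g+2)})$. It is NP-hard to approximate the genus within any factor smaller than $11/8$. Under the Unique Games Conjecture, it is NP-hard to approximate it within any constant factor.
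\end{theo}

\paragraph{Technical contributions over \cite{HK}.}
The method of \cite{HK} compares two embeddings of almost the same graph, and repairs one of them with handles or twisted handles. Such repairs control the Euler genus but not orientability. Our starting point is to ask what it costs to remove the twists. The answer rests on a rigidity theorem that needs no assumption on connectivity or face-width.

\begin{theo}\label{rigidity}
Let $\Pi$ and $\Pi'$ be embeddings of a graph $G$, of Euler genus $h$ and $h'$. There is a set $X$ of at most $88(h+h')$ vertices such that a cycle of $G-X$ is one-sided in $\Pi$ if and only if it is one-sided in $\Pi'$.
\end{theo}

\begin{cor}\label{formula}
Let $\Pi$ be an embedding of $G$ of Euler genus $h$, and let $\tau$ be the least number of vertices meeting all its one-sided cycles. Then $g(G)\le h+\tau/2$ and $\tau\le 88(h+2g(G))$.
\end{cor}

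Thus $g(G)=\Theta(h+\tau)$ for \emph{every} embedding with $h=O(g(G))$. The closest earlier results are the exact formulas for the genus of graphs in the projective plane \cite{FHRR} and in the Klein bottle \cite{RT}, and a theorem of Mohar and Schrijver \cite{MS}. They express the genus through a shortest system of curves blocking all one-sided curves, with an additive error $O(h^2)$. That error is too large when $h$ is comparable to $g(G)$. Corollary~\ref{formula} gives up a constant factor and makes the error linear.

We also borrow an idea from \cite{HK}: a re-embedding argument forces exponential growth along nested cycles, so that only $O(\log s)$ of them matter behind a separator of size $s$. We need a constructive version, which we prove from scratch. No statement of \cite{HK} is assumed.

\paragraph{Implications for excluded minors.}
A \emph{$c$-approximate Kuratowski system} is a set $\mathcal F$ of pairs $(F,j)$, where $F$ is a graph and $j$ an integer, such that:
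\begin{itemize}
\item membership in $\mathcal F$ is in NP;
\item $g(F)\ge j$ for all $(F,j)\in\mathcal F$;
\item every graph $G$ has a minor $F$ with $(F,j)\in\mathcal F$ for some $j\ge g(G)/c$.
\end{itemize}
The first condition is a weak way of saying that the obstructions are explicit.

\begin{cor}\label{nokura}
Suppose that $\mathrm{NP}\ne\mathrm{coNP}$. Then there is no $c$-approximate Kuratowski system with $c<11/8$. Under the Unique Games Conjecture, there is none for any constant $c$.
\end{cor}

\section{Overview of the proof and the paper}

Let $G$ have genus $g$. The algorithm first ignores orientability and then restores it.

\begin{itemize}
\item \textbf{We find an embedding $\Pi$ of Euler genus $O(g)$, possibly nonorientable (Proposition~\ref{start}).}
We maintain a vertex set $Y$ that cuts $G$ into planar parts with few attachments each. We show that either $|Y|=O(g)$, or $Y$ can be made smaller, or some edge can be deleted and later put back at no cost.

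\item \textbf{We show that $\Pi$ is close to being orientable (Theorem~\ref{rigidity}).}
We compare $\Pi$ with an optimal orientable embedding. After cutting both along their short noncontractible curves, Euler's formula shows that they have almost the same faces.

\item \textbf{We remove the twists of $\Pi$ by solving one instance of \MU{} (Lemmas~\ref{repair} and~\ref{corners}).}
The instance has optimum $O(g)$, and each violated constraint costs $O(1)$ in genus.

\item \textbf{We show that this last step cannot be avoided (Proposition~\ref{reduction}).}
Given an instance of \MU{}, we replace vertices by planar hubs and edges by wide twisted bands. The two colors become the two mirror images of a hub.
\end{itemize}

Sections~\ref{sec:def} and~\ref{sec:prelim} contain the notation and the preliminary results. Section~\ref{sec:tools} proves the structural results, and Section~\ref{sec:start} constructs $\Pi$. Section~\ref{sec:main} completes both reductions, and Section~\ref{sec:concl} discusses open questions. We do not optimize constants or running times.

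\section{Definitions and Notation}\label{sec:def}

\subsubsection*{Graphs and bridges}
Graphs are finite and simple. Let $S\subseteq V(G)$. An \emph{$S$-bridge} is either an edge with both ends in $S$, or a component $U$ of $G-S$ together with all edges from $U$ to $S$ and their ends. We call $U$ its \emph{interior}, and its vertices in $S$ its \emph{attachments}. The bridges of a cycle $M$ are the $V(M)$-bridges other than the edges of $M$.

\subsubsection*{Embeddings}
We follow \cite{MT}. An \emph{embedding} $\Pi$ is a rotation system with a signature. Equivalently, it is a surface with boundary made of one disk for each vertex and one band for each edge. Its boundary circles are the \emph{faces}. Capping them gives a closed surface for each component of $G$, and $\eg(\Pi)$ is the sum of the Euler genera of these surfaces. The least value of $\eg(\Pi)$ over orientable embeddings is $2g(G)$. A subgraph $H$ inherits an embedding $\Pi[H]$. A drawing without crossings in a surface of Euler genus $h$ induces an embedding of Euler genus at most $h$.

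A \emph{corner} is an arc of the boundary of a vertex disk between two consecutive bands. A path is \emph{exposed} if, on one of its two sides, no edge is attached at its internal vertices. A single vertex is an exposed path.

The \emph{face-width} of an embedding of a connected graph is the least number of points in which a noncontractible closed curve meets the graph. It is infinite on the sphere. Otherwise it is attained by a simple curve that meets the graph only in vertices.

\subsubsection*{The intersection form}
The intersection number modulo $2$ is a symmetric bilinear form $\Omega$ on the cycle space of an embedded graph. Its restriction to the cycle space of a subgraph $H$ has rank $\eg(\Pi[H])$. Disjoint cycles are orthogonal. If two cycles $Z,Z'$ meet in a single path, possibly a vertex, then $\Omega(Z,Z')=1$ exactly when $Z$ arrives and leaves on opposite sides of $Z'$. We use two consequences of these standard facts (see \cite{SS} for similar rank arguments).
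\begin{enumerate}
\item[(R1)] If $H_1,\dots,H_k$ are vertex-disjoint subgraphs, then $\sum_i\eg(\Pi[H_i])\le\eg(\Pi)$.
\item[(R2)] If cycles $Z_1,Z_1',\dots,Z_k,Z_k'$ satisfy $\Omega(Z_i,Z'_j)=\delta_{ij}$, then $k\le\eg(\Pi)$.
\end{enumerate}

\subsubsection*{Min UnCut}
We write $u(H)$ for the optimum of \MU{} on $H$. An equivalent problem is to violate as few constraints as possible in a system of constraints $x\ne y$ and $x=y$ on Boolean variables. Indeed, we can represent them by paths of length three and two, respectively.

\section{Preliminary results}\label{sec:prelim}

\subsection{Known results}

The first statement is due to Robertson and Vitray \cite{RV}; see also \cite[Section 5.5]{MT}.

\begin{prop}\label{RV}
Let $G$ be connected and embedded with face-width at least $3$ in a surface other than the sphere.
\begin{enumerate}
\item[(a)] Exactly one $3$-connected component $K$ of $G$ is nonplanar. It inherits an embedding in the same surface with the same face-width. A cycle of $G$ with at most two vertices in $K$ is contractible. Every other cycle is homotopic to the cycle of $K$ that visits the same vertices of $K$ in the same order.
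\item[(b)] Every face of $K$ is an induced cycle whose deletion leaves $K$ connected. Two distinct faces of $K$ share at most two vertices.
\end{enumerate}
\end{prop}

\begin{prop}\label{sep}
The following hold.
\begin{enumerate}
\item[(a)] \cite{RST} A planar graph with no $N\times N$ grid minor has treewidth at most $6N-5$.
\item[(b)] \cite{GM2} Let $P$ have treewidth less than $t$, and let $T\subseteq V(P)$. Then $P$ is the union of edge-disjoint subgraphs $P_1,P_2$ such that $W=V(P_1)\cap V(P_2)$ has size at most $t$ and each $P_i-W$ contains at most $\frac23|T|$ vertices of $T$.
\item[(c)] \cite{DV,LT} There is a constant $c_0$ such that, for all $r\ge1$, every $n$-vertex graph of genus at most $g$ has a set of at most $c_0(\sqrt{gn}+n/\sqrt r)$ vertices whose deletion leaves components with at most $r$ vertices.
\end{enumerate}
\end{prop}

Part (c) combines the planarizing set of size $O(\sqrt{gn})$ from \cite{DV} with the iterated planar separator theorem of \cite{LT}.

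\begin{prop}\label{known}
The following hold.
\begin{enumerate}
\item[(a)] \cite{ACMM} \MU{} has a randomized polynomial-time $O(\sqrt{\log n})$-approximation.
\item[(b)] Given $H$ and $k\ge1$, it is NP-hard to distinguish $u(H)\le k$ from $u(H)>ck$ for every $c<11/8$ \cite{HHMOW}. Under the Unique Games Conjecture, this holds for every constant $c$ \cite{Khot}.
\item[(c)] \cite{KW} Given a graph and a set $T$ of vertices, one can find in randomized polynomial time a set of $O(|T|^3)$ vertices that contains, for all $A,B\subseteq T$, a smallest vertex set meeting all paths from $A$ to $B$.
\end{enumerate}
\end{prop}

\subsection{Gluing and counting}

\begin{lem}\label{glue}
Let $H$ and $D$ be embedded with Euler genus $h$ and $h'$. Suppose that $H\cap D$ consists of $m$ disjoint paths, each exposed in both embeddings. Then $H\cup D$ has an embedding of Euler genus at most $h+h'+2m$, and at most $h+h'$ if $m=1$.
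\end{lem}

\begin{proof}
Shrink the two surfaces with boundary so that the paths lie on their boundaries, and glue them along the paths. Each gluing lowers the Euler characteristic by one and changes the number of boundary circles by at most one. It therefore raises the Euler genus by at most two, and by zero if it joins two components.
\end{proof}

\begin{lem}\label{euler}
Let a bipartite graph with parts $A$ and $B$ be drawn in a surface of Euler genus $h$. The vertices of $B$ of degree at least $3$ have total degree at most $6(|A|+h)$. The vertices of $B$ of degree $2$ have at most $3(|A|+h)$ distinct neighborhoods.
\end{lem}

\begin{proof}
By Euler's formula, an $n$-vertex graph in this surface has at most $3(n+h)$ edges, and at most $2(n+h)$ edges if it is bipartite. So the total degree $d$ in the first statement satisfies $d\le2(|A|+d/3+h)$. The neighborhoods in the second statement are the edges of a graph on $A$ drawn in the surface.
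\end{proof}

\begin{lem}\label{bridges}
Let $G$ have an embedding of Euler genus $h$, and let $S\subseteq V(G)$.
\begin{enumerate}
\item[(a)] The $S$-bridges with at least three attachments have at most $6(|S|+h)$ attachments in total. At most $3(|S|+h)$ pairs of vertices occur as the attachment set of an $S$-bridge.
\item[(b)] At most $4h$ of the $S$-bridges are nonplanar.
\item[(c)] At most $3|S|+8h$ of the $S$-bridges $B$ have exactly two attachments $u,v$ with $B+uv$ nonplanar.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), contract the interiors, subdivide the edges inside $S$, and apply Lemma~\ref{euler}.

Call a bridge $B$ \emph{crossed} if it contains cycles $Z_B,Z'_B$ with $\Omega(Z_B,Z'_B)=1$ that each have at most one vertex in $S$ and have no common vertex in $S$. Color $S$ red and blue at random. With probability at least $1/4$, the cycle $Z_B$ has no blue vertex and $Z'_B$ has no red vertex. For distinct bridges $B_1,B_2$ with this property, $Z_{B_1}$ and $Z'_{B_2}$ are disjoint. By (R2), at most $4h$ bridges are crossed.

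Let $B$ be a bridge with nonempty interior $U$ that is not crossed. Then $\Omega$ vanishes on $U$, so $U$ is embedded in the sphere. Each edge from $U$ to $S$ starts in a face of $U$. Two edges to the same attachment start in the same face. Otherwise, together with a path in $U$, they would form a cycle that has odd intersection with a cycle of $U$ separating the two faces. Moreover, two edges to one attachment and two edges to another cannot alternate around a face, as the two resulting cycles would have odd intersection. We can thus draw all attachments inside the faces of $U$, and $B$ is planar. This proves (b).

Suppose in addition that $B$ has exactly two attachments $u,v$, and that $B+uv$ is nonplanar. Then $u$ and $v$ were drawn in distinct faces of $U$. Let $Z_B$ be a cycle of $U$ separating these faces. For each pair $u,v$, set aside one such bridge. For each remaining one, let $Z'_B$ consist of a $u$--$v$ path in $B$ and a $u$--$v$ path in the bridge set aside. These cycles satisfy the hypothesis of (R2), so at most $h$ bridges remain. The count in (c) is therefore at most $4h+3(|S|+h)+h$.
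\end{proof}

\section{Structural tools for the main proof}\label{sec:tools}

\subsection{Comparing two embeddings}

We first treat large face-width. As in the uniqueness theorems of \cite{RV,Moh95}, we follow a face of one embedding in the other embedding. A constant face-width does not force uniqueness, but it confines the differences to few vertices.

\begin{lem}\label{wide}
Let $\Pi$ and $\Pi'$ be embeddings of a connected graph $G$, both of face-width at least $36$. There is a set $X$ of at most $18\eg(\Pi)$ vertices such that $\Pi$ and $\Pi'$ have the same one-sided cycles in $G-X$.
\end{lem}

\begin{proof}
If $G$ is planar, both embeddings are spherical by Proposition~\ref{RV}(a), and we take $X=\emptyset$. Otherwise, the component $K$ of Proposition~\ref{RV}(a) is the same for both embeddings, and a set that works for $K$ works for $G$. So we may assume that $G$ is $3$-connected.

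Call a face of $\Pi$ \emph{broken} if it is not a face of $\Pi'$. Let $X$ be the set of vertices that lie on at least two broken faces.

Let $v\notin X$. All but at most one of the pairs of edges that are consecutive at $v$ in $\Pi$ are consecutive in $\Pi'$. So the two rotations at $v$ are equal or opposite. After local changes, we may assume that they are equal for all $v\notin X$. Every edge of $G-X$ lies on a face that is not broken. Since its ends have degree at least $3$, this face and the rotations determine its signature. The signatures therefore agree on $G-X$, and so do the one-sided cycles. It remains to bound $|X|$.

\begin{claim}
Every broken face $F$ contains at least $36$ vertices of $X$.
\end{claim}

\begin{claimproof}
By Proposition~\ref{RV}(b), $F$ has a single bridge. Suppose that $F$ bounds a disk in $\Pi'$. The bridge is not in the disk, as $G$ is nonplanar. So $F$ is a face of $\Pi'$, a contradiction. Thus $F$ is noncontractible in $\Pi'$.

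The cycle $F$ meets $X$, since otherwise it would be a face of $\Pi'$. The vertices of $X$ cut $F$ into segments. Each segment runs along a face of $\Pi'$, because the embeddings agree at its internal vertices and on the edges between them. Pushing each segment into such a face gives a noncontractible curve that meets $G$ only in $V(F)\cap X$.
\end{claimproof}

Let $b$ be the number of broken faces and let $h=\eg(\Pi)$. The incidence graph $J$ between the broken faces and $X$ is drawn in the surface of $\Pi$. Two faces share at most two vertices, so by Lemma~\ref{euler} at most $6(b+h)$ vertices of $X$ have degree $2$ in $J$. The other vertices of $X$ have total degree at most $6(b+h)$. Hence
\[36b\le|E(J)|\le18(b+h).\]
It follows that $b\le h$ and $|X|\le|E(J)|/2\le18h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigidity}]
The \emph{potential} of an embedding is the sum of $2k-1$ over its components of Euler genus $k>0$. By (R1), it does not increase when vertices are deleted.

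Suppose that some component has face-width at most $35$ in one of the two embeddings, and delete the vertices on a curve attaining it. Cutting the surface along this curve gives either one surface of smaller Euler genus, or two surfaces of positive Euler genus with the same total. In both cases the potential of that embedding drops. The process thus stops after at most $2(h+h')$ rounds, and at most $70(h+h')$ vertices are deleted.

Now apply Lemma~\ref{wide} to each remaining component. By (R1), this deletes at most $18h$ further vertices.
\end{proof}

\subsection{Removing the twists}

Let $\Pi$ be an embedding of a connected graph $G$, and let $h=\eg(\Pi)$. An \emph{assignment} chooses one of the two orientations of each band, viewed as a surface. A corner is \emph{bad} if its two bands induce opposite orientations on the vertex disk. Equivalently, they induce opposite orientations on the disk capping the face at that corner. Hence every vertex and every face has an even number of bad corners.

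Let $\varphi(\Pi)$ be the least number of bad corners of an assignment. Computing it is an instance of \MU{}, with one variable for each edge and one constraint for each corner.

\begin{lem}\label{repair}
From an assignment with $b$ bad corners, one can construct in polynomial time an orientable embedding of $G$ of Euler genus at most $h+b/2$.
\end{lem}

\begin{proof}
The bad corners at a vertex, if there are any, divide the bands at that vertex into an even number of runs. Turn over every second run: reverse its order, and give each of its bands a half twist. All bands at each vertex now induce the same orientation on its disk, so the new embedding is orientable.

Each corner that was not bad still joins the same two sides of bands. So every face without a bad corner survives, and at most $b/2$ faces are lost. The bound follows from Euler's formula.
\end{proof}

\begin{lem}\label{corners}
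If a vertex set $X$ meets all one-sided cycles of $\Pi$, then $\varphi(\Pi)\le2|X|+2h$.
\end{lem}

\begin{proof}
Since $\Pi[G-X]$ is orientable, some assignment has all its bad corners at vertices of $X$. Choose one with the least number $b$ of bad corners. In the surface $\Sigma$ of $\Pi$, put a point in each face. For each bad corner, draw an edge through it from its vertex to the point of its face. Let $\Gamma$ be the multigraph formed by these edges. Each face has an even number of bad corners, so $|V(\Gamma)|\le|X|+b/2$.

Suppose that $\Sigma\setminus\Gamma$ is disconnected, and reverse the assignment on the edges of $G$ that lie in one region. The corners between this region and the others were bad and are no longer bad. No other corner changes. This contradicts the choice of $b$.

So no nonzero element of the cycle space of $\Gamma$ bounds in $\Sigma$. This space therefore has dimension at most $\dim H_1(\Sigma;\mathbb Z_2)=h$. Hence $b\le|V(\Gamma)|+h\le|X|+b/2+h$.
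\end{proof}

\begin{proof}[Proof of Corollary~\ref{formula}]
We may assume that $G$ is connected. Lemmas~\ref{repair} and~\ref{corners} give $2g(G)\le2h+\tau$. For the second bound, apply Theorem~\ref{rigidity} to $\Pi$ and an orientable embedding of Euler genus $2g(G)$.
\end{proof}

\subsection{Nested cycles}

Let $G$ be connected. A \emph{plane piece} of $G$ is a pair $(P,T)$, where $P$ is a subgraph drawn in the sphere, and $T\subseteq V(P)$ contains every vertex of $P$ incident with an edge outside $P$. Disjoint cycles $C_0,\dots,C_k$ of $P$ are \emph{nested} if they bound closed disks $\Delta(C_0)\subset\dots\subset\Delta(C_k)$ that contain no vertex of $T$.

In this subsection, ``inside'' and ``outside'' refer to the drawing of $P$. The sides on which edges are attached refer to the embedding $\Pi$.

\begin{lem}\label{cap}
Let $I,C,O$ be nested cycles of a plane piece, let $e$ be an edge drawn in the interior of $\Delta(I)$, and let $\Pi$ be an embedding of $G-e$. Let $A$ be the subgraph drawn in the closed annulus between $I$ and $O$, and let $a=\eg(\Pi[A])$. One can find in polynomial time a subgraph $H$ of $G$ with no vertex in $\Delta(I)$, and an embedding of $G$ of Euler genus at most $\eg(\Pi[H])+12a$.
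\end{lem}

\begin{proof}
Starting from $C$, choose a cycle $M$ such that $I,M,O$ are nested and $\Delta(M)$ is maximal. Let $B_I$ and $B_O$ be the bridges of $M$ that contain $I$ and $O$. Call the other bridges \emph{small}. As $G$ is connected, they lie strictly between $I$ and $O$. By maximality, a small bridge drawn outside $M$ has only one attachment, and we redraw it inside $M$.

Call the edges of $B_O$ incident with $M$ \emph{outer edges}. The ends outside $M$ of any two outer edges are joined by a path in $(A\cap B_O)-V(M)$, through $O$ if necessary. Similarly, any two attachments of $B_I$ are joined by a path in $A\cap B_I$ with no internal vertex on $M$.

Suppose that $a=0$. Then $M$ is two-sided in $\Pi$. All outer edges are on the same side of $M$, since two on opposite sides would lie on a cycle $Z$ of $A$ with $\Omega(Z,M)=1$. So $M$ is a face of $\Pi[H]$ for $H=M\cup B_O$, and we draw all other bridges in this face.

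Suppose now that $a\ge1$. Let $v_1,\dots,v_q$ be the attachments of $B_I$ in their order on $M$. They cut $M$ into \emph{segments}. By planarity, each small bridge has all its attachments in one segment. We work on the path $M[v_1,v_q]$, along which the two sides are well defined.

Divide this path greedily into \emph{arcs}. An arc that starts at $v_i$ is the longest path $M[v_i,v_j]$ whose outer edges are all on the same side; if there is none, it is the vertex $v_i$, and $j=i$. The first arc starts at $v_1$, and the arc after $M[v_i,v_j]$ starts at $v_{j+1}$. Let $x_1,\dots,x_m$ be the first vertices of the arcs.

\begin{claim}
$m\le 6a$.
\end{claim}

\begin{claimproof}
Let $2\le j\le m-2$ with $j\equiv2\pmod3$. By the greedy choice, $M[x_j,x_{j+1}]$ has outer edges on both sides. So $A\cap(M\cup B_O)$ has a cycle $Z_j$ that meets $M$ in a subpath of $M[x_j,x_{j+1}]$, arriving and leaving on opposite sides. Let $Z'_j$ consist of $M[x_{j-1},x_{j+2}]$ and a path through $A\cap B_I$. Then $\Omega(Z_j,Z'_j)=1$, and $Z_i$ is disjoint from $Z'_j$ for $i\ne j$. By (R2), $\lfloor(m-1)/3\rfloor\le a$. So $m\le3a+3\le6a$.
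\end{claimproof}

Let $D$ be the union of the arcs, of $B_I$, and of the small bridges whose attachments all lie in one arc. Let $H$ be the union of $M$, of $B_O$, and of the other small bridges. Then $H\cup D=G$, and $H\cap D$ consists of the $m$ arcs.

The arcs are exposed in the planar drawing of $D$ inside $\Delta(M)$. A small bridge in $H$ is attached to a segment that lies in no arc, so it avoids the internal vertices of the arcs. Hence the arcs are also exposed in $\Pi[H]$. Lemma~\ref{glue} concludes the proof.
\end{proof}

The next lemma is our version of the growth argument of \cite{HK}. For $s\ge1$, let $\ell(s)=1+\lceil\log_{13/12}(2s)\rceil$. An edge $e$ is \emph{deep} if there are a plane piece $(P,T)$ with $T\neq\emptyset$ and nested cycles $C_0,\dots,C_{3\ell(|T|)}$ of $P$ with $e\in E(C_0)$. Note that $G-e$ is then connected.

\begin{lem}\label{deep}
Given a deep edge $e$ with its piece and cycles, and an embedding $\Pi$ of $G-e$, one can find in polynomial time an embedding of $G$ of Euler genus at most $\eg(\Pi)$.
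\end{lem}

\begin{proof}
Let $h=\eg(\Pi)$, $s=|T|$ and $\ell=\ell(s)$. Let $\gamma_i$ be the Euler genus that $\Pi$ induces on the subgraph of $P-e$ drawn in $\Delta(C_{3i})$. Let $a_i$ be the Euler genus that it induces on the closed annulus between $C_{3i+1}$ and $C_{3i+3}$. By (R1), $\gamma_{i+1}\ge\gamma_i+a_i$.

For each $0\le i<\ell$, Lemma~\ref{cap} and (R1) give an embedding of $G$ of Euler genus at most $h-\gamma_i+12a_i$. We are done unless $12a_i>\gamma_i$ for all $i$. In that case $\gamma_1\ge1$ and $\gamma_{i+1}\ge\frac{13}{12}\gamma_i$, so $\gamma_\ell\ge2s$.

Delete the edges of $P$ and the vertices of $P-T$. By (R1), what remains has Euler genus at most $h-2s$ in $\Pi$. By Lemma~\ref{glue}, gluing the planar drawing of $P$ to it along $T$ costs at most $2s$.
\end{proof}

\section{A first embedding, ignoring orientability}\label{sec:start}

We split planar pieces recursively, as is done for protrusion decompositions \cite{FLST}.

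\begin{lem}\label{split}
There is a constant $s_0\ge2$ such that, for every fixed $r$, the following can be done in polynomial time. Given a plane piece $(P,T)$ of a connected graph with $|T|\le r$, find either a deep edge, or a set $Z\subseteq V(P)$ with $|Z|\le|T|$ such that every $(T\cup Z)$-bridge of $P$ has at most $s_0$ attachments. If $|T|\le s_0$, the output is $Z=\emptyset$.
\end{lem}

\begin{proof}
For $s\ge1$, let $N(s)=(6\ell(s)+2)\lceil\sqrt{s+1}\,\rceil$. This is $O(\sqrt s\log(2s))$, so we can choose $s_0$ such that $6N(s)\le s^{2/3}/15$ for all $s>s_0$. We prove the lemma by induction on $s=|T|$, with the stronger bound $|Z|\le s-s^{2/3}$. If $s\le s_0$, take $Z=\emptyset$.

Let $s>s_0$, and suppose that $P$ has an $N(s)\times N(s)$ grid minor. It can be found in polynomial time because $s\le r$. The grid contains $s+1$ disjoint square subgrids of side $6\ell(s)+2$, each with $3\ell(s)+1$ concentric cycles. A grid has only one drawing in the sphere. So the corresponding cycles of $P$ fall into $s+1$ concentric families, whose outer cycles bound disjoint disks. One of these disks avoids $T$, and we have found a deep edge.

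Otherwise, apply Proposition~\ref{sep}(a) and (b) with $t=6N(s)$, finding $P_1,P_2$ and $W$ by exhaustive search over $W$. Let $T_i=(T\cap V(P_i))\cup W$. Each $(P_i,T_i)$ is a plane piece. There are real numbers $b_1,b_2\in[s/3,2s/3]$ with sum $s$ such that $|T_i|\le b_i+t<s$.

By induction we find a deep edge, or sets $Z_1,Z_2$ with $|Z_i|\le b_i+t-b_i^{2/3}$. Let $Z=W\cup Z_1\cup Z_2$. Every $(T\cup Z)$-bridge of $P$ is a $(T_i\cup Z_i)$-bridge of some $P_i$. Since $b_1^{2/3}+b_2^{2/3}\ge\frac65s^{2/3}$, we get
\[|Z|\le s+3t-\tfrac65s^{2/3}\le s-s^{2/3}.\qedhere\]
\end{proof}

\begin{prop}\label{start}
Given a connected graph $G$, one can find in deterministic polynomial time an embedding of $G$ of Euler genus $O(g(G))$.
\end{prop}

\begin{proof}
Let $g=g(G)$ and $r=\lceil(84s_0c_0)^2\rceil$. Call a vertex set $Y$ \emph{good} if every $Y$-bridge is planar and has at most $s_0$ attachments. We start with the good set $Y=V(G)$.

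For each $T\subseteq Y$ with $|T|\le r$, consider each planar $T$-bridge $P$ with attachment set $T$ and nonempty interior $U$. Apply Lemma~\ref{split} to $(P,T)$.
\begin{itemize}
\item If it returns a deep edge, delete this edge and restart with $Y=V(G)$.
\item If it returns $Z$ with $|Z\cap U|<|Y\cap U|$, replace $Y$ by $(Y\setminus U)\cup(Z\cap U)$, which is again good.
\end{itemize}
After polynomially many steps, neither case occurs. By Lemma~\ref{deep}, applied to the deleted edges in reverse order, it suffices to embed the final graph. We still call it $G$. Its genus is at most $g$, so Lemma~\ref{bridges} applies with $h\le2g$.

\begin{claim}
$|Y|=O(g)$.
\end{claim}

\begin{claimproof}
Form a minor $J$ of $G$ whose vertex set contains $Y$, as follows. Contract the interior of each $Y$-bridge with at least three attachments to a vertex. Replace the bridges with two attachments by edges, and delete the other interiors. By Lemma~\ref{bridges}(a), $J$ has $n\le3|Y|+4g$ vertices.

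Apply Proposition~\ref{sep}(c) to $J$. In the resulting set, replace each contracted vertex by the attachments of its bridge. We obtain $S\subseteq Y$ with
\[|S|\le s_0c_0\big(\sqrt{gn}+n/\sqrt r\big),\]
such that every component $U$ of $G-S$ contains at most $r$ vertices of $Y$.

Let $P$ be the $S$-bridge with interior $U$, and let $T$ be its attachment set. Suppose that $P$ is planar. If $|T|>r$, then $|Y\cap U|\le|T|$ trivially. If $|T|\le r$, the same holds because the algorithm has stopped, and moreover $Y\cap U=\emptyset$ if $|T|\le2$. By Lemma~\ref{bridges}(a) and (b),
\[|Y|\le|S|+6(|S|+2g)+8gr\le7s_0c_0\sqrt{gn}+\frac n{12}+(12+8r)g.\]
As $n\le3|Y|+4g$ and $r$ is a constant, this gives $|Y|=O(g)$.
\end{claimproof}

We now divide the $Y$-bridges with at least two attachments into planar parts. For each pair $u,v$, the bridges $B$ with attachment set $\{u,v\}$ and $B+uv$ planar form one part, which is planar. Every other bridge is a part on its own. By Lemma~\ref{bridges}(a) and (c), the parts have $O(|Y|+g)=O(g)$ attachments in total. By Lemma~\ref{glue}, their planar drawings can be glued into an embedding of Euler genus $O(g)$. The bridges with at most one attachment are then added at no cost.
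\end{proof}

\section{Main proof}\label{sec:main}

\subsection{From Min UnCut to embeddings}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
The genus is additive over components, so let $G$ be connected and let $g=g(G)$. Proposition~\ref{start} gives an embedding $\Pi$ of Euler genus $h=O(g)$. By Corollary~\ref{formula} and Lemma~\ref{corners},
\begin{equation}\label{phi}
\varphi(\Pi)\le178h+352g=O(g).
\end{equation}
The algorithm for \MU{} finds an assignment with at most $\alpha\varphi(\Pi)$ bad corners. Lemma~\ref{repair} turns it into an orientable embedding of Euler genus at most $h+\alpha\varphi(\Pi)/2=O(\alpha g)$.
\end{proof}

To obtain a ratio that depends on $g$ rather than $n$, we use the compression method of Kratsch and Wahlstr\"om \cite{KW}.

\begin{lem}\label{opt}
Given an instance of \MU{} with optimum $\varphi$, one can find in randomized polynomial time a solution of cost $O(\varphi\sqrt{\log(\varphi+2)})$.
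\end{lem}

\begin{proof}
The case $\varphi=0$ is easy to recognize and solve. Otherwise, take any solution, of cost $k$. After negating variables, the satisfied constraints are equalities and the $k$ violated ones are inequalities. In the graph of the equalities, attach a pendant edge at each of the two variables of each inequality. Apply Proposition~\ref{known}(c) to the line graph, with $T$ the set of pendant edges. This gives a set $Z$ of $O(k^3)$ edges.

An optimal solution divides $T$ into two classes, according to the values of the variables. The equalities that it violates separate these classes. Replace them by a smallest separating set contained in $Z$, and assign values according to the sides of this set. An inequality can become violated only if one of its pendant edges is in the set. So the new solution is still optimal, and it satisfies all equalities outside $Z$.

We can therefore contract these equalities without changing the optimum. The resulting instance has $O(k^3)$ constraints, and Proposition~\ref{known}(a) finds a solution of cost $O(\varphi\sqrt{\log(k+2)})$. We repeat this as long as the cost decreases. At the end $k=O(\varphi\sqrt{\log(k+2)})$, which implies the bound.
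\end{proof}

\subsection{From embeddings to Min UnCut}

A twisted band of width $\rho$ costs about $\rho/2$ handles. This is the phenomenon behind the formulas of \cite{FHRR,MS}. For our graphs it has a short direct proof.

\begin{prop}\label{reduction}
Let $H$ be a connected graph with $m\ge1$ edges, and let $\rho\ge3$. In time polynomial in $m$ and $\rho$, one can construct a graph $G$ of maximum degree $4$ with
\[(\rho-2)\,u(H)\le2g(G)\le\rho\,u(H)+m.\]
Moreover, from an orientable embedding of $G$ of Euler genus $k$, one can compute in polynomial time a coloring of $H$ with at most $k/(\rho-2)$ monochromatic edges.
\end{prop}

\begin{proof}
For each vertex $x$ of $H$, of degree $d$, take a cylindrical grid with $d\rho$ concentric cycles and $d\rho$ radial paths. We call it the \emph{hub} of $x$, and draw it in a disk. Divide the vertices of its outer cycle into $d$ groups of $\rho$ consecutive vertices, one for each edge at $x$. Number each group $1,\dots,\rho$ clockwise.

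For each edge $xy$ of $H$, take a grid with $\rho$ rows and $4(m(\rho+1)+1)$ columns, called the \emph{strip} of $xy$. For each $i$, join one end of row $i$ to vertex $i$ of the corresponding group at $x$, and the other end to vertex $i$ of the corresponding group at $y$. This defines $G$.

\medskip\noindent\emph{Upper bound.}
The graph $G$ is drawn in a surface made of one disk for each hub and one band for each strip. This gives an embedding of Euler genus at most $m$. Take an optimal coloring of $H$, and orient each disk clockwise or counterclockwise according to its color. Both ends of a strip are numbered clockwise, so the orientations extend over it exactly when its ends have different colors. On each other strip, change the orientation along one column. This creates $2\rho$ bad corners. Lemma~\ref{repair} gives $2g(G)\le m+\rho\,u(H)$.

\medskip\noindent\emph{Lower bound.}
Let $\Pi$ be an embedding of $G$ of Euler genus $k$ in an oriented surface. If $k>m(\rho+1)$, any coloring will do. Otherwise, by (R1), each strip has four consecutive columns on which $\Pi$ induces a spherical embedding. A $\rho\times4$ grid is a subdivision of a $3$-connected graph, so this is the standard embedding or its mirror image.

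In the strip of $e=xy$, let $Q_{x,e}$ and $Q_{y,e}$ be the two middle columns of these four, with $Q_{x,e}$ nearer to $x$. Consider the $\rho$ edges that leave $Q_{x,e}$ towards $x$. When $Q_{x,e}$ is contracted, they appear clockwise in $\Pi$ in the order $1,\dots,\rho$ or in the order $\rho,\dots,1$. Call the pair $(x,e)$ \emph{positive} or \emph{negative} accordingly. The pairs $(x,e)$ and $(y,e)$ have opposite signs.

Color each vertex $x$ with the majority sign of its pairs, breaking ties arbitrarily. Let $n_x$ be the number of its pairs of the other sign. Every monochromatic edge belongs to such a pair, so there are at most $\sum_xn_x$ monochromatic edges. It remains to show that $(\rho-2)\sum_xn_x\le k$.

At the hub of $x$, repeatedly match and remove two groups of opposite signs that are consecutive among the remaining groups. This matches $n_x$ pairs of groups. For each matched pair, join vertex $i$ of one group to vertex $\rho+1-i$ of the other, for all $i$. These connections do not cross, so they can be realized by disjoint paths in the hub, each using two radial paths and its own concentric cycle.

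Extend these paths along the rows up to the columns $Q_{x,e}$. Each matched pair yields a subgraph consisting of two columns and $\rho$ paths between them. Over all hubs, these subgraphs are pairwise vertex-disjoint.

In one of them, contract the two columns and suppress the vertices of degree $2$. We obtain two vertices joined by $\rho$ edges. The signs are opposite and the paths reverse the numbering, so the edges have the \emph{same} clockwise order at both vertices. A facial walk therefore advances by one edge at each vertex, and there are at most two faces. By Euler's formula, the subgraph has Euler genus at least $\rho-2$ in $\Pi$. The bound follows from (R1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
We may assume that $H$ is connected and not bipartite. Take $\rho=2+\lceil(m+2)/\varepsilon\rceil$, so that $\rho+m\le(1+\varepsilon)(\rho-2)$. The algorithm for the genus finds an orientable embedding of the graph of Proposition~\ref{reduction}, of Euler genus at most $\alpha(\rho+m)u(H)$. It yields a coloring with at most $(1+\varepsilon)\alpha\,u(H)$ monochromatic edges.
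\end{proof}

\begin{proof}[Proof of Theorem~\ref{ratios} and Corollary~\ref{nokura}]
For the algorithm, use Lemma~\ref{opt} in the proof of Theorem~\ref{main}(a), together with \eqref{phi}.

Let $c<c'$, where $c'$ is a gap for which Proposition~\ref{known}(b) applies. Let $(H,k)$ be an instance. We may assume that $H$ is connected, since joining two components by an edge does not change $u(H)$. Choose $\rho=O(m)$ with $c'(\rho-2)\ge c(\rho+m)$, and let $j_0=(\rho+m)k/2$. The graph $G$ of Proposition~\ref{reduction} satisfies $g(G)\le j_0$ if $u(H)\le k$, and $g(G)>cj_0$ if $u(H)>c'k$. This proves the hardness statements, even for estimating the value of the genus.

Suppose that $\mathcal F$ is a $c$-approximate Kuratowski system. In the second case, $G$ has a minor $F$ with $(F,j)\in\mathcal F$ for some $j>j_0$. In the first case it has none. Having such a minor is a property in NP, so $\mathrm{NP}=\mathrm{coNP}$.
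\end{proof}

\section{Conclusion}\label{sec:concl}

Up to a constant factor, the difficulty of approximating the genus lies entirely in choosing consistent orientations, and this choice is \MU{}. Any progress on the gap between superconstant hardness and the ratio $O(\sqrt{\log n})$ for that problem transfers to the genus.

Our results concern the recognizability of obstructions. They do not determine the optimal order of the excluded minors for orientable surfaces, which is part of the open problem of \cite{HK}. The running time in Proposition~\ref{start} also has a very large exponent, which should be avoidable. Finally, one may hope to combine the sharp leading term of \cite{MS} with our linear error.

\begin{prob}
Does every embedding $\Pi$ of a connected graph $G$ satisfy $|4g(G)-\varphi(\Pi)|=O(\eg(\Pi))$?
\end{prob}

\end{document}
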